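\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks[1]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Av}{\mathop{\mathrm{Av}}\nolimits}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\D}{{\rm d}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\QED}{\mbox{}\hfill$\Box$}

\begin{document}

\title{Global axisymmetric stability of Burgers vortices,\\
uniformly in the Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Burgers vortex is known to be stable under three-dimensional
perturbations, provided these are small in a sense that becomes more and
more restrictive as the Reynolds number grows. We remove the smallness
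assumption, at every Reynolds number, for perturbations which are
axisymmetric with swirl and periodic along the axis. Our estimates hold
for all Leray solutions and have absolute constants. They imply that
suitable solutions become smooth near, and converge to the Burgers vortex
around, almost every material point of the axis of the straining flow.
They also show that any axisymmetric vortex of circulation $\Gamma$ and
radius $R$, placed in a strain of rate $\gamma$, collapses onto the Burgers
vortex at time $\gamma^{-1}\log(\gamma R^2/\nu)$ and thereafter dissipates
energy at the rate $\gamma\Gamma^2/8\pi$ per unit length, up to errors
bounded independently of the viscosity $\nu$. Without any symmetry, we
prove that no Leray solution exceeds this rate on average. The main tool is
a sharp inequality on the half-line, which turns the energy-Casimir
functional behind Rayleigh's criterion into a Lyapunov function for the
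viscous, strained flow.
\end{abstract}

\section{Introduction}\label{sec.intro}

Since the work of Burgers \cite{Bu} and Townsend \cite{To}, the small
scales of turbulence have often been pictured as thin vortices maintained
by an ambient strain. The model has a striking property. A steady vortex of
circulation $\Gamma$ in an axisymmetric strain of rate $\gamma$ dissipates
energy at the rate $\gamma\Gamma^2/8\pi$ per unit length, whatever the
value of the viscosity $\nu$. For this computation to be relevant, however,
the vortex has to emerge from initial data which look nothing like it, and
it has to do so when the Reynolds number $|\Gamma|/\nu$ is large. One is
thus led to a question of {\em global} stability, in the vanishing
viscosity regime.

For {\em two-dimensional} flows, global stability is understood. Lundgren's
change of variables \cite{Lu} removes the strain, and the theorem of Gallay
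and Wayne \cite{GW1} shows that every solution with integrable vorticity
converges to a Burgers vortex. The proof uses the maximum principle and the
entropy of the scalar vorticity, together with a compactness argument.
Quantitative estimates at high Reynolds number are available close to the
vortex, see \cite{Ga} and the survey \cite{GM2}.

In {\em three dimensions} the vorticity obeys no maximum principle, and the
classical energy method is inconclusive \cite{LH}. Stability under small
perturbations was proved by Gallay and Wayne \cite{GW2} at low Reynolds
number, and by Gallay and Maekawa \cite{GM} at any Reynolds number.
Maekawa, Miura and Prange \cite{MMP} extended the analysis to a singular
time-dependent strain, and allowed for a large two-dimensional component in
the data. In all these works the part of the perturbation that depends on
the axial variable must be small. Moreover, the admissible size obtained in
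\cite{GM} tends to zero as the Reynolds number increases, and strong
transient growth is seen numerically \cite{SR}. We know of no published
result that covers large three-dimensional perturbations.

In this paper we treat {\em axisymmetric perturbations with swirl, of
arbitrary size}, and we obtain estimates that are {\em uniform in the
Reynolds number}. This class contains the usual mechanisms by which a
vortex core is disrupted: centrifugal instability, axial jets, area-varying
waves, and the recirculating bubbles of vortex breakdown. We work with weak
solutions, so that singularities are not excluded either. We also prove a
sharp bound on the dissipation which requires no symmetry. Global stability
without symmetry is {\em not} established here, and the remark at the end
of this section says what remains open.

\medskip
Let us describe the setting. We consider solutions of the Navier-Stokes
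equations
\begin{equation}\label{eq.NS}
  \partial_t V + (V,\nabla)V \,=\, \nu\Delta V - \nabla P~, \qquad
  \nabla\cdot V \,=\, 0~,
\end{equation}
in $\R^3$ of the form $V = \gamma Mx + U$, where $\gamma > 0$ and
$M = \mathrm{diag}(-\frac12,-\frac12,1)$. We write $\Omega = \nabla\times U$,
$x = (x_h,x_3)$, $r = |x_h|$, and denote by $e_r,e_\theta,e_3$ the
cylindrical frame. The Gaussian vortex with unit circulation and core
parameter $s > 0$ is
\begin{equation}\label{def.Theta}
  \Theta_s(x) \,=\, \frac{1-e^{-r^2/4s}}{2\pi r}\,e_\theta~,
\end{equation}
and the {\em Burgers vortex} is the steady solution
$U^B = \Gamma\Theta_{\nu/\gamma}$, with vorticity $\Omega^B$.

Except in Theorem~\ref{thm.main3}, we measure lengths in units of
$(\nu/\gamma)^{1/2}$ and times in units of $1/\gamma$. Then
$\nu = \gamma = 1$, the circulation becomes $\alpha = \Gamma/\nu$, and the
Burgers vortex is $\alpha U^G$, where $U^G = \Theta_1$ has vorticity
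$G = (4\pi)^{-1}e^{-r^2/4}e_3$. We put $V^B = Mx + \alpha U^G$ and call
$P^B$ the corresponding pressure. The perturbations $u = V - V^B$ and
$p = P - P^B$ satisfy
\begin{equation}\label{eq.u}
  \partial_t u + (Mx,\nabla)u + Mu + \nabla\cdot F + \nabla p \,=\,
  \Delta u~, \qquad \nabla\cdot u \,=\, 0~,
\end{equation}
where $F = u\otimes u + \alpha(U^G\otimes u + u\otimes U^G)$. As usual, the
pressure is given by the singular integrals
\begin{equation}\label{eq.p}
  \nabla p \,=\, \nabla(-\Delta)^{-1}\bigl(\partial_i\partial_j F_{ij}
  + 3\,\partial_3 u_3\bigr)~.
\end{equation}
We write $\omega = \nabla\times u$, so that $\Omega = \alpha G + \omega$.

The initial data are assumed to be periodic in $x_3$, with an arbitrary
period $\ell > 0$. Because of the strain, the period at time $t$ is
$\ell e^t$. All norms are taken {\em per unit length} of the vortex: if $f$
has period $\ell'$ in $x_3$, we set
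\[
  \Av(f) \,=\, \frac{1}{\ell'}\int_0^{\ell'}\!\!\int_{\R^2} f
  \dd x_h\dd x_3~,
\]
and we define $\langle u,v\rangle = \Av(u\cdot v)$,
$\|u\|^2 = \langle u,u\rangle$, and $\|f\|_1 = \Av(|f|)$. For
divergence-free fields one has $\|\nabla u\| = \|\omega\|$.

Let $u_0$ be divergence-free and $\ell$-periodic, with $\|u_0\| < \infty$.
A {\em Leray solution} is a distributional solution of \eqref{eq.u},
\eqref{eq.p} with the following properties. It has period $\ell e^t$ at
time $t$. The map $t \mapsto u(x_h,ye^t,t)$ is weakly continuous with
values in $L^2(\R^2\times\R/\ell\Z)$, and $u(0) = u_0$. Finally, for all
$t \ge 0$,
\begin{equation}\label{eq.energy}
  \frac12\|u(t)\|^2 + \int_0^t\Bigl(\|\nabla u\|^2 + \frac32\|u_3\|^2\Bigr)
  \dd\tau \,\le\, \frac12\|u_0\|^2 - \alpha\int_0^t
  \langle u,(u,\nabla)U^G\rangle\dd\tau \,<\, \infty~.
\end{equation}
For smooth solutions, \eqref{eq.energy} is the identity obtained by testing
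\eqref{eq.u} with $u$. A Leray solution is {\em suitable} if $(V,P)$
satisfies the local energy inequality of \cite{CKN}. Since $V^B$ is a
smooth solution, this amounts to
\begin{equation}\label{eq.LEI}
  \partial_t|u|^2 + \nabla\cdot\bigl(|u|^2V + 2pu\bigr) - \Delta|u|^2
  + 2|\nabla u|^2 + 2u\cdot(u,\nabla)V^B \,\le\, 0
\end{equation}
in the sense of distributions. In the variables $(e^{t/2}x_h,e^{-t}x_3)$,
equation \eqref{eq.u} is posed on a fixed domain and its coefficients are
bounded on finite time intervals. The standard construction, in which the
advecting velocity is mollified, therefore gives a global suitable Leray
solution for each $u_0$. That solution is {\em axisymmetric} (its
cylindrical components do not depend on $\theta$) if $u_0$ is. Our results
do not depend on how the solutions are constructed.

\medskip
The first theorem is a stability estimate with no restriction on the size
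of the data.

\begin{thm}\label{thm.main1}
Let $\alpha \in \R$ and assume that $\|r u_{0,\theta}\|_1 < \infty$. Every
axisymmetric Leray solution satisfies, for all $t \ge 0$,
\begin{equation}\label{est.main1}
  \|u(t)\|^2 + \int_0^t\Bigl(\frac23\|\nabla u\|^2 + 3\|u_3\|^2\Bigr)\dd\tau
  \,\le\, \|u_0\|^2 + \min\Bigl\{\frac{|\alpha|}{4\pi}\|ru_{0,\theta}\|_1\,,~
  4\|e^{r^2/8}\omega_{0,3}\|^2\Bigr\}~.
\end{equation}
\end{thm}

The hypothesis says that the perturbation has finite angular momentum per
unit length. The second term in the minimum may be infinite. When it is
finite, \eqref{est.main1} is a bound in which $\alpha$ does not appear at
all: in these norms, transient amplification does not grow with the
Reynolds number, whatever the amplitude.

Next we turn to convergence. For $y \in \R$, the field
\begin{equation}\label{def.uy}
  u^y(x,t) \,=\, u(x_h,\,x_3 + ye^t,\,t)
\end{equation}
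is what is seen by an observer who starts on the axis at height $y$ and
drifts with the strain. It is also a solution of \eqref{eq.u}, with the
translated initial data $u_0(\cdot + ye_3)$.

\begin{thm}\label{thm.main2}
In the situation of Theorem~\ref{thm.main1}, assume that $u$ is suitable.
Then the following holds for almost every $y \in \R$. For any ball
$B \subset \R^3$, the field $u^y(\cdot,t)$ is smooth in $B$ for all
sufficiently large $t$, and
\[
  \lim_{t\to\infty}\|u^y(t)\|_{C^k(B)} \,=\, 0~, \qquad
  \hbox{for all } k \in \N~.
\]
\end{thm}

Thus, up to an arbitrarily small vertical shift, all axisymmetric data lead
to the Burgers vortex. Some restriction on the behavior at infinity is
needed for this, as is shown by Sullivan's steady two-celled vortex
\cite{Su}, in which $u_3$ grows linearly with $x_3$.

In the physical problem the initial flow is given and $\nu$ is small. The
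data are then very far from the Burgers vortex, whose core is of size
$(\nu/\gamma)^{1/2}$. The next result, stated in the original units, covers
that situation.

\begin{thm}\label{thm.main3}
Let $U_0 = \Gamma\Theta_{R^2} + v_0$, where $\Gamma \in \R$, $R > 0$, and
$v_0$ is divergence-free, axisymmetric and periodic in $x_3$. Assume that
\[
  E_0 \,:=\, \frac12\|v_0\|^2 + \frac{|\Gamma|}{4\pi R^2}
  \|rv_{0,\theta}\|_1 + \frac{\Gamma^2}{10} \,<\, \infty~.
\]
Let $0 < \nu \le \gamma R^2$ and $T_\nu = \gamma^{-1}\log(\gamma R^2/\nu)$.
Every axisymmetric Leray solution with $U(0) = U_0$ satisfies, for all
$t \ge T_\nu$,
\begin{equation}\label{est.main3}
  \frac12\|U(t)-U^B\|^2 + \nu\int_0^{T_\nu}\!\|\Omega\|^2\dd\tau
  + \frac{\nu}{3}\int_{T_\nu}^t\|\Omega-\Omega^B\|^2\dd\tau
  + \frac{3\gamma}{2}\int_0^t\|U_3\|^2\dd\tau \,\le\, E_0~.
\end{equation}
\end{thm}

Note that $E_0$ depends neither on $\nu$ nor on $\gamma$. The initial
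vorticity may change sign and may violate Rayleigh's criterion. Since
$\nu\|\Omega^B\|^2 = \gamma\Gamma^2/8\pi$, the triangle inequality and
\eqref{est.main3} give
\begin{equation}\label{est.zeroth}
  \biggl|\Bigl(\nu\int_{T_\nu}^t\|\Omega\|^2\dd\tau\Bigr)^{1/2}
  - \Bigl(\frac{\gamma\Gamma^2}{8\pi}\,(t-T_\nu)\Bigr)^{1/2}\biggr|
  \,\le\, (3E_0)^{1/2}~, \qquad t \ge T_\nu~.
\end{equation}
Burgers' viscosity-independent dissipation law is therefore obeyed by all
these solutions, with an error that is uniform as $\nu \to 0$. On the other
hand, at most $E_0$ is dissipated during the whole interval $[0,T_\nu]$.
For $\Gamma \neq 0$, the time $T_\nu$ at which the vortex forms is thus
sharp up to an additive error of order $E_0/(\gamma\Gamma^2)$.

Our last result holds for general three-dimensional flows.

\begin{thm}\label{thm.main4}
Let $\alpha \in \R$. Every Leray solution, axisymmetric or not, satisfies
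\begin{equation}\label{est.main4}
  \frac1T\int_0^T\Bigl(\|\Omega\|^2 + \frac32\|u_3\|^2\Bigr)\dd t \,\le\,
  \frac{\alpha^2}{8\pi} + \frac{C}{\sqrt T}~, \qquad T \ge 1~,
\end{equation}
where $C$ depends only on $\alpha$ and $\|u_0\|$.
\end{thm}

Since $\|\alpha G\|^2 = \alpha^2/8\pi$, the laminar vortex {\em maximizes}
the mean dissipation at every Reynolds number. A turbulent vortex with
nonzero mean axial kinetic energy, if there is one, dissipates strictly
less.

\medskip
Here is an outline of the argument. The right-hand side of
\eqref{eq.energy} has no sign and is large with $\alpha$. It disappears if
one uses instead the total kinetic energy relative to that of the vortex,
$H = \frac12\|u\|^2 + \alpha\langle u,U^G\rangle$, for which
\begin{equation}\label{eq.Hformal}
  \frac{\D H}{\D t} \,\le\, \frac{\alpha^2}{8\pi} - \|\Omega\|^2
  - \frac32\|u_3\|^2~.
\end{equation}
A truncated form of \eqref{eq.Hformal} gives Theorem~\ref{thm.main4}. The
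truncation is in the spirit of the background flow method of Hopf and of
Doering and Constantin \cite{DC}. However, $H$ is neither positive nor
decreasing. In the axisymmetric case the normalized circulation
$h = 2\pi rU_\theta/\alpha$ solves a drift-diffusion equation. We add to $H$
a multiple of $\Av(\Psi(h))$, where the convex function $\Psi$ is chosen so
that the Burgers vortex minimizes the sum.

For ideal fluids this construction is classical. It is the energy-Casimir
method of Arnold \cite{Ar}, which was applied to swirling flows by Szeri
and Holmes \cite{SH}, and the sum is known in meteorology as the available
energy of the vortex, see Codoban and Shepherd \cite{CS}. The idea of using
Arnold's functionals in the presence of viscosity appears in the work of
Gallay and \v{S}ver\'ak \cite{GS}, for small planar perturbations. In our
problem the strain feeds energy into the flow, and there is no general
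reason for the sum to decrease. That it does so, at any amplitude, is the
content of the sharp inequality proved in Section~\ref{sec.radial}, which
is the main new ingredient. The estimates of Theorems~\ref{thm.main1} and
\ref{thm.main3} follow in Section~\ref{sec.global}, and
Theorem~\ref{thm.main2} is deduced in Section~\ref{sec.conv} by a weighted
energy estimate and $\varepsilon$-regularity.

\medskip\noindent{\bf Remark.} Three questions are left open. First, we do
not know whether the Burgers vortex attracts large non-axisymmetric
perturbations when $|\alpha|$ is large. Proposition~\ref{prop.main} locates
the difficulty. If $\tilde u$ denotes the non-axisymmetric part of an
arbitrary Leray solution, it shows that \eqref{est.main1} remains true once
$\frac{|\alpha|}{4\pi}\int_0^t\Av(r|\tilde u||\nabla\tilde u|)\dd\tau$ is
added to the right-hand side. Second, we cannot exclude a null set of
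exceptional heights in Theorem~\ref{thm.main2}. Third, we obtain no
pointwise rate of convergence. For small data, the theorem of \cite{GM}
gives exponential convergence uniformly in $x_3$, and it is not contained
in our results.


\section{Preliminaries}\label{sec.pre}

This section contains the two balance laws on which everything rests. No
symmetry is assumed. We use the material coordinate
$y = x_3e^{-t} \in \R/\ell\Z$, in which $\Av$ is the integral with respect
to the fixed measure $\ell^{-1}\D x_h\dd y$. The operator
$\partial_t + x_3\partial_3$ is then the time derivative at fixed $(x_h,y)$,
and $\partial_3 = e^{-t}\partial_y$. By \eqref{eq.energy} and Gronwall's
lemma, $\|u(t)\|$ is locally bounded. Moreover $u(t) \to u_0$ strongly in
$L^2$ as $t \to 0$.

\subsection{The energy balance}\label{subsec.energy}

The vortices \eqref{def.Theta} solve the heat equation and are
self-similar:
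\begin{equation}\label{eq.Theta}
  \partial_s\Theta_s \,=\, \Delta\Theta_s~, \qquad
  \frac12(x_h\cdot\nabla_h + 1)\Theta_s \,=\, -s\Delta\Theta_s~.
\end{equation}
They satisfy $|\Theta_s| \le r/(8\pi s)$ and $|\nabla\Theta_s| \le C/s$. For
$s \ge 1$, the difference $\varphi_s = U^G - \Theta_s$ is a smooth
divergence-free field with Gaussian decay in $x_h$. Frullani's formula
gives
\begin{equation}\label{eq.Frullani}
  \|\varphi_s\|^2 \,=\, \frac{1}{4\pi}\log\frac{(1+s)^2}{4s} \,\le\,
  \frac{\log s}{4\pi}~, \qquad
  \Av\bigl(|\Theta_s|^2 - |U^G|^2\bigr) \,=\, -\frac{\log s}{4\pi}~.
\end{equation}

\begin{lem}\label{lem.energy}
Let $u$ be a Leray solution, and let $s : [0,T] \to [1,\infty)$ satisfy
$\dot s = -(1+s)$. Put
$H_s(t) = \frac12\|u(t)\|^2 + \alpha\langle u(t),\varphi_{s(t)}\rangle$.
Then, for $0 \le t \le T$,
\begin{equation}\label{est.energy}
  H_s(t) + \int_0^t\Bigl(\|\Omega\|^2 + \frac32\|u_3\|^2\Bigr)\dd\tau
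  \,\le\, H_s(0) + \frac{\alpha^2t}{8\pi}
  + \frac{C_0|\alpha|}{s(T)}\sup_{[0,T]}\|u\|^2~,
\end{equation}
where $C_0$ is an absolute constant.
\end{lem}

\noindent{\bf Proof.} We test \eqref{eq.u} with $\varphi = \varphi_{s(t)}$,
which is horizontal and independent of $x_3$. This gives
\begin{align*}
  \frac{\D}{\D t}\langle u,\varphi\rangle \,&=\, \Bigl\langle u\,,\,
  \partial_t\varphi + \Delta\varphi - \frac12(x_h\cdot\nabla_h+1)\varphi
  \Bigr\rangle + \langle u,(u,\nabla)\varphi\rangle \\
  &\quad~ + \alpha\langle u,(U^G,\nabla)\varphi\rangle
  + \alpha\langle U^G,(u,\nabla)\varphi\rangle~.
\end{align*}
Both $U^G$ and $\varphi$ are of the form $f(r)e_\theta$. Hence each term in
the second line is the scalar product of $u$ with a rapidly decaying field
of the form $f(r)e_r$. Such a field is a gradient, so these terms vanish.
By \eqref{eq.Theta},
\[
  \partial_t\varphi + \Delta\varphi - \frac12(x_h\cdot\nabla_h+1)\varphi
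  \,=\, 2\Delta U^G - (\dot s + 1 + s)\Delta\Theta_s \,=\, 2\Delta U^G~.
\]
Since $\Delta U^G = -\nabla\times G$, we arrive at
\[
  \frac{\D}{\D t}\langle u,\varphi\rangle \,=\, -2\langle\omega,G\rangle
  + \langle u,(u,\nabla)(U^G-\Theta_s)\rangle~.
\]
We integrate in time, multiply by $\alpha$, and add the result to
\eqref{eq.energy}. The terms containing $\nabla U^G$ cancel, and
$\|\omega\|^2 + 2\alpha\langle\omega,G\rangle = \|\Omega\|^2 - \alpha^2/8\pi$.
What is left is $-\alpha\int_0^t\langle u,(u,\nabla)\Theta_s\rangle\dd\tau$.
This is bounded by the last term in \eqref{est.energy}, because
$|\nabla\Theta_s| \le C/s$ and $\int_0^T s^{-1}\dd\tau \le 2/s(T)$. \QED

\subsection{The circulation and its Casimirs}\label{subsec.circ}

Assume that $\alpha \neq 0$. We decompose $u = \bar u + \tilde u$, where
$\bar u$ is obtained by averaging the cylindrical components of $u$ over
$\theta$. We set
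\[
  \sigma \,=\, \frac{r^2}{4}~, \qquad \kappa \,=\, \frac{\alpha}{2\pi}~,
  \qquad N \,=\, \frac{\alpha^2}{4\pi}~,
\]
and we introduce the normalized circulation
\begin{equation}\label{def.h}
  h \,=\, h_* + \delta~, \qquad \hbox{where} \quad
  h_*(\sigma) \,=\, 1-e^{-\sigma}~, \quad
  \delta \,=\, \frac{r\bar u_\theta}{\kappa}~.
\end{equation}
A prime denotes a derivative with respect to $\sigma$. For axisymmetric
functions we write
\[
  \iint f \,=\, \frac1\ell\int_0^\ell\!\!\int_0^\infty f\dd\sigma\dd y
  \,=\, \frac{1}{4\pi}\Av(f)~.
\]
The azimuthal means of $\Omega_3$ and $\omega_3$ are $\kappa h'/2$ and
$\kappa\delta'/2$. Therefore
\begin{equation}\label{eq.split}
  \|\Omega\|^2 \,=\, N\iint(h')^2 + Z~, \qquad
  \|\omega\|^2 \,=\, N\iint(\delta')^2 + Z~,
\end{equation}
with the same remainder
$Z = \|\omega_h\|^2 + \|(\nabla\times\tilde u)_3\|^2 \ge 0$. For almost
every $(y,t)$, the function $h$ has a derivative in $L^2(0,\infty)$. It
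vanishes at $\sigma = 0$, because $|\bar u_\theta|/r \le |\nabla\bar u|$ is
square integrable.

The azimuthal mean of the $\theta$-component of \eqref{eq.NS} does not
involve the pressure. With $\partial_t$ taken at fixed $(\sigma,y)$, it
reads
\begin{equation}\label{eq.h}
  \partial_t h + \bar u\cdot\nabla h \,=\, \sigma(h''+h') + \partial_3^2h
  + f~, \qquad \sigma > 0~,
\end{equation}
where $-\kappa f$ is the azimuthal mean of
$re_\theta\cdot(\tilde u,\nabla)\tilde u$. In particular,
\begin{equation}\label{def.R}
  N\int_0^T\!\!\iint|f|\dd t \,\le\, \cR(T) \,:=\, \frac{|\alpha|}{8\pi}
  \int_0^T\Av\bigl(r|\tilde u||\nabla\tilde u|\bigr)\dd t~.
\end{equation}
Of course $\cR = 0$ for axisymmetric solutions.

We now choose the Casimir. Let $W : \R \to [0,1]$ be the continuous
nonincreasing function defined by $W(c) = 1$ for $c \le 0$, $W(c) = 0$ for
$c \ge 1$, and
\begin{equation}\label{def.W}
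  W(1-q) \,=\, \frac{1-q}{\log(1/q)} \,=\, \int_0^1q^\tau\dd\tau~, \qquad
  0 < q < 1~.
\end{equation}
Thus $W(h_*) = h_*/\sigma$. Up to a constant factor, $W(c)$ is the angular
velocity of the Burgers vortex on the cylinder where $h_* = c$. We set
\[
  \Psi(c) \,=\, \int_c^\infty W(\tau)\dd\tau~, \qquad
  a(c) \,=\, \begin{cases} -\D W/\D c & \hbox{if } 0 < c < 1\,,\\
  0 & \hbox{otherwise}\,.\end{cases}
\]
The function $\Psi$ is convex and nonincreasing, its second derivative is
$a$, and $0 \le \Psi(c) \le |1-c|$. The integral formula in \eqref{def.W}
shows that $\Psi(0) = \log2$, that $W(1-q) \ge q$, and that $W(1-q)$ is a
concave function of $q \in [0,1]$.

\begin{lem}\label{lem.Casimir}
Let $u$ be a Leray solution with $\|r\bar u_{0,\theta}\|_1 < \infty$. Let
either $\Phi = \Psi$ and $b = a$, or $\Phi(c) = |1-c|$ and $b = 0$. If
$T_0 \ge 0$, then for almost every $T \ge T_0$
\begin{align}\nonumber
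  \iint\Phi(h(T)) &+ \int_{T_0}^T\!\!\iint\Bigl(\Phi(h)
  + \sigma b(h)(h')^2\Bigr)\dd t \\ \label{est.Casimir}
  \,&\le\, e^{-T_0}\iint\Phi(h(0)) + \Phi(0)\bigl(T-T_0+1-e^{-T_0}\bigr)
  + \frac{\cR(T)}{N}~.
\end{align}
\end{lem}

Formally, this follows from \eqref{eq.h}, the chain rule, and the identity
$\int_0^\infty\sigma(\phi''+\phi')\dd\sigma = \phi(0) -
\int_0^\infty\phi\dd\sigma$ applied to $\phi = \Phi(h)$. The proof for weak
solutions is given in Section~\ref{sec.app}.


\section{The radial problem}\label{sec.radial}

If we add \eqref{eq.Hformal} to $N$ times the differential form of
\eqref{est.Casimir}, the circulation contributes to the dissipation, at
each height, through the functional
\[
  I[h] \,=\, \int_0^\infty\Bigl(\bigl(1+\sigma a(h)\bigr)(h')^2
  + \Psi(h)\Bigr)\dd\sigma~.
\]
It competes with the constant source term $\frac12 + \log2$. The next
result shows that the dissipation always wins.

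\begin{prop}\label{prop.radial}
Let $h : [0,\infty) \to \R$ be locally absolutely continuous, with
$h(0) = 0$ and $h' \in L^2(0,\infty)$. Then
\begin{equation}\label{est.radial}
  I[h] \,\ge\, \frac12 + \log2 + \frac13\int_0^\infty
  \bigl(h'-e^{-\sigma}\bigr)^2\dd\sigma~.
\end{equation}
\end{prop}

Equality holds for $h = h_*$, as will be clear from the proof. The
functional $I$ is not convex in $h$. On increasing profiles, however, it is
convex if one takes $h$ as the independent variable and $\log\sigma$ as the
unknown. This is reminiscent of McCann's displacement convexity \cite{Mc}.
We exploit it through a pointwise inequality, so that no inverse function
is needed.

\medskip\noindent{\bf Proof.} We may assume that $I[h] < \infty$.

\smallskip\noindent{\em Step 1: Reduction to monotone profiles.} Let
\[
  k(\sigma) \,=\, \min\Bigl\{1\,,\,\max_{[0,\sigma]}h\Bigr\}~.
\]
This function is nondecreasing and absolutely continuous, with $k(0) = 0$.
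At almost every point, either $k' = 0$, or $k = h$ and $k' = h'$. Indeed,
$k$ is locally constant on the open set $\{k > h\}$, and $k \ge h$ wherever
$k < 1$. Hence
\[
  (h')^2 \,=\, (k')^2 + (h'-k')^2~, \qquad a(h)(h')^2 \,\ge\, a(k)(k')^2~,
  \qquad \Psi(h) \,\ge\, \Psi(k)~,
\]
so that $I[h] \ge I[k] + \int(h'-k')^2\dd\sigma$. We shall prove that
\begin{equation}\label{est.k}
  I[k] \,\ge\, \frac12 + \log2 + \frac12\int_0^\infty
  \bigl(k'-e^{-\sigma}\bigr)^2\dd\sigma~.
\end{equation}
This implies \eqref{est.radial}, because
$\frac13(\xi+\eta)^2 \le \xi^2 + \frac12\eta^2$ for all real $\xi,\eta$.

Since $\Psi(k)$ is integrable, $k(\sigma) \to 1$ as $\sigma \to \infty$.
Fubini's theorem then gives
$\int\Psi(k)\dd\sigma = \int\sigma W(k)k'\dd\sigma$. Expanding the square,
we see that \eqref{est.k} is equivalent to
\begin{equation}\label{est.L}
  \int_0^\infty L\dd\sigma \,\ge\, \frac34 + \log2~, \quad \hbox{where}\quad
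  L \,=\, \Bigl(\frac12+\sigma a(k)\Bigr)(k')^2
  + \bigl(e^{-\sigma}+\sigma W(k)\bigr)k' \,\ge\, 0~.
\end{equation}

\smallskip\noindent{\em Step 2: A pointwise inequality.} We work on the
interval $(\sigma_-,\sigma_+)$ where $0 < k < 1$, and we set
\[
  q \,=\, 1-k~, \qquad \lambda \,=\, \log(1/q)~, \qquad
  z \,=\, \log(\sigma/\lambda)~.
\]
Thus $z \equiv 0$ if $k = h_*$. We write $W$ and $a$ for $W(k)$ and $a(k)$.
By \eqref{def.W},
\begin{equation}\label{eq.Wa}
  \lambda W \,=\, 1-q~, \qquad \lambda qa \,=\, W-q \,\ge\, 0~.
\end{equation}
We introduce the following function of $k$:
\[
  A \,=\, \lambda^2q^2\Bigl(\frac{1}{2\lambda}+a\Bigr) \,=\,
  q - q^2 - \frac12\lambda q^2~.
\]
It satisfies $0 < A \le \min(q,\lambda)$, as well as
\begin{equation}\label{eq.A}
  \frac{A}{\lambda q} \,=\, W - \frac q2~, \qquad
  -\frac{\D A}{\D k} \,=\, 1 - \frac{3q}{2} - \lambda q~.
\end{equation}

By the arithmetic-geometric mean inequality,
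\[
  \Bigl(\frac12+\sigma a\Bigr)(k')^2 + \frac A\sigma \,\ge\,
  2\sqrt A\,\Bigl(\frac{e^{-z}}{2\lambda}+a\Bigr)^{1/2}k'~.
\]
For fixed $\lambda$ and $a$, the square root in the right-hand side is a
log-convex, hence convex, function of $z$. Its value at $z = 0$ is
$\sqrt A/(\lambda q)$, and its derivative there is $-q/(4\sqrt A)$. Since
$k' \ge 0$, we deduce that
\begin{equation}\label{est.L1}
  \Bigl(\frac12+\sigma a\Bigr)(k')^2 \,\ge\,
  \Bigl(\frac{2A}{\lambda q} - \frac{qz}{2}\Bigr)k' - \frac A\sigma~.
\end{equation}
On the other hand, $e^{-\sigma} \ge q - q(\sigma-\lambda)$ and
$\sigma-\lambda \ge \lambda z$ by convexity of the exponential. Using
\eqref{eq.Wa}, we find
\begin{equation}\label{est.L2}
  e^{-\sigma} + \sigma W \,\ge\, 1 + (W-q)(\sigma-\lambda) \,\ge\,
  1 + (1-q-\lambda q)z~.
\end{equation}
Finally $\lambda' = k'/q$, so that by \eqref{eq.A}
\[
  -(Az)' \,=\, \Bigl(1-\frac{3q}{2}-\lambda q\Bigr)zk' - \frac A\sigma
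  + \frac{A}{\lambda q}\,k'~.
\]
Combining this identity with \eqref{est.L1}, \eqref{est.L2} and
\eqref{eq.A}, we obtain
\begin{equation}\label{est.calib}
  L \,\ge\, -(Az)' + \Bigl(1 + W(k) - \frac{1-k}{2}\Bigr)k'~, \qquad
  \hbox{a.e. in } (\sigma_-,\sigma_+)~.
\end{equation}

\smallskip\noindent{\em Step 3: Integration.} The integral of the last term
in \eqref{est.calib} over $(\sigma_-,\sigma_+)$ is
$1 + \Psi(0) - \frac14 = \frac34 + \log2$. To get \eqref{est.L}, it remains
to verify that
\[
  \liminf_{\sigma\to\sigma_-}Az \,\ge\, 0~, \qquad
  \limsup_{\sigma\to\sigma_+}Az \,\le\, 0~.
\]
As $\sigma \to \sigma_-$ we have $\lambda \to 0$ and
$\lambda \le 2k \le 2\sigma^{1/2}\|k'\|_{L^2}$. Thus $z \ge \log\lambda - C$,
and the first claim follows from $A \le \lambda$. As $\sigma \to \sigma_+$
we have $q \to 0$. Since $W(1-q) \ge q$ and $\Psi(k)$ is nonincreasing in
$\sigma$, we also have $\frac12\sigma q^2 \le \sigma\Psi(k) \le I[k]$. Thus
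$z \le 2\log(1/q) + C$, and the second claim follows from $A \le q$. \QED


\section{Global estimates}\label{sec.global}

\subsection{The Lyapunov function}\label{subsec.Lyap}

We keep the notations of Section~\ref{subsec.circ}. Whenever
$\|r\bar u_\theta\|_1 < \infty$, that is $\iint|\delta| < \infty$, we can
define
\begin{equation}\label{def.E}
  H \,=\, \frac12\|u\|^2 + \alpha\langle u,U^G\rangle~, \qquad
  \cC \,=\, \iint\Psi(h)~, \qquad
  \cE \,=\, H + N\Bigl(\cC - \frac12\Bigr)~.
\end{equation}

\begin{lem}\label{lem.E}
We have $\cE = \frac12\|u\|^2 + N\iint D$, where
\begin{equation}\label{est.D}
  0 \,\le\, D \,\le\, \min\Bigl\{|\delta|\,,\,\frac12e^\sigma\delta^2\Bigr\}~.
\end{equation}
\end{lem}

\noindent{\bf Proof.} Since $W(h_*) = h_*/\sigma$, we have
$\alpha\langle u,U^G\rangle = N\iint W(h_*)\delta$. For the same reason,
$\int\Psi(h_*)\dd\sigma = \int\sigma W(h_*)h_*'\dd\sigma = \frac12$. The
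formula for $\cE$ thus holds with
\[
  D \,=\, \Psi(h) - \Psi(h_*) + W(h_*)\delta \,=\,
  \int_{h_*}^h\bigl(W(h_*)-W(c)\bigr)\dd c~.
\]
As $W$ is nonincreasing with values in $[0,1]$, we get
$0 \le D \le |\delta|$. The function $q \mapsto W(1-q)$ is concave on
$[0,1]$ and vanishes at $0$. Its chords through the point $q = e^{-\sigma}$
therefore have slope at most $e^\sigma W(h_*) \le e^\sigma$. Since $W$ is
constant on either side of $[0,1]$, it follows that
$|W(c)-W(h_*)| \le e^\sigma|c-h_*|$ for all $c \in \R$. This gives the other
bound. \QED

\begin{prop}\label{prop.main} Let $\alpha \neq 0$, and let $u$ be any Leray
solution such that $\|r\bar u_{0,\theta}\|_1 < \infty$. For all
$T \ge T_0 \ge 0$,
\begin{align}\nonumber
  \frac12\|u(T)\|^2 &+ \int_0^{T_0}\|\Omega\|^2\dd t
  + \frac13\int_{T_0}^T\|\omega\|^2\dd t + \frac32\int_0^T\|u_3\|^2\dd t \\
  \label{est.prop}
  \,&\le\, H(0) + \frac{NT_0}{2} + N\Bigl(e^{-T_0}\cC(0)
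  + (1-e^{-T_0})\log2 - \frac12\Bigr) + \cR(T)~.
\end{align}
If $T_0 = 0$, the right-hand side is equal to $\cE(0) + \cR(T)$.
\end{prop}

\noindent{\bf Proof.} We may assume that $\cR(T) < \infty$. By weak
continuity of $u$, it is enough to treat almost every $T$. (The endpoint
case $T = T_0$ is discussed at the end.)

Lemma~\ref{lem.Casimir} with $\Phi(c) = |1-c|$ shows that
$\|r\bar u_\theta(T)\|_1 < \infty$ for almost every $T$. We fix such a time
and let $s(T) \to \infty$ in Lemma~\ref{lem.energy}. Since
$|\Theta_s| \le r/(8\pi s)$, we have $H_s \to H$ at both times $0$ and $T$.
Therefore
\begin{equation}\label{est.H}
  H(T) + \int_0^T\Bigl(\|\Omega\|^2 + \frac32\|u_3\|^2\Bigr)\dd t \,\le\,
  H(0) + \frac{NT}{2}~.
\end{equation}
We add to \eqref{est.H} the inequality \eqref{est.Casimir} with
$\Phi = \Psi$, multiplied by $N$. On the interval $(T_0,T)$ we move the
constant source terms to the left-hand side. Apart from
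$\frac32\|u_3\|^2$, the integrand there is then
\[
  \|\Omega\|^2 + N\iint\Bigl(\Psi(h)+\sigma a(h)(h')^2\Bigr)
  - N\Bigl(\frac12+\log2\Bigr)~.
\]
By \eqref{eq.split} and Proposition~\ref{prop.radial}, this is equal to
\[
  Z + \frac N\ell\int_0^\ell\Bigl(I[h]-\frac12-\log2\Bigr)\dd y \,\ge\,
  Z + \frac N3\iint(\delta')^2 \,\ge\, \frac13\|\omega\|^2~.
\]
Subtracting $N/2$ from both sides, we obtain \eqref{est.prop} with $\cE(T)$
in place of $\frac12\|u(T)\|^2$. By Lemma~\ref{lem.E}, this is the stronger
statement.

The null set of excluded times can be taken independent of rational $T_0$.
The case $T = T_0 > 0$ then follows by approximating $T$ and $T_0$ from
below, and the case $T = T_0 = 0$ is Lemma~\ref{lem.E}. \QED

\subsection{Proof of Theorems~\ref{thm.main1} and \ref{thm.main3}}

If $\alpha = 0$, both statements follow at once from \eqref{eq.energy}. We
thus assume that $\alpha \neq 0$, and we apply Proposition~\ref{prop.main}
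with $\cR = 0$.

\medskip\noindent{\bf Proof of Theorem~\ref{thm.main1}.} We take $T_0 = 0$.
It remains to bound $2N\iint D$ at the initial time. By \eqref{est.D},
\[
  2N\iint D \,\le\, 2N\iint|\delta| \,=\,
  \frac{|\alpha|}{4\pi}\|ru_{0,\theta}\|_1~.
\]
Assume next that $\|e^{r^2/8}\omega_{0,3}\|^2 = N\iint e^\sigma(\delta')^2$
is finite. For almost every $y$, both $\delta$ and $\delta'$ are integrable
in $\sigma$, so that
\[
  e^{\sigma/2}\delta(\sigma) \,=\, -\int_\sigma^\infty
  e^{-(\tau-\sigma)/2}\,e^{\tau/2}\delta'(\tau)\dd\tau~.
\]
Young's inequality gives
$\int e^\sigma\delta^2\dd\sigma \le 4\int e^\sigma(\delta')^2\dd\sigma$. By
\eqref{est.D} again, $2N\iint D \le 4\|e^{r^2/8}\omega_{0,3}\|^2$. \QED

\medskip\noindent{\bf Proof of Theorem~\ref{thm.main3}.} When we pass to
dimensionless variables, $E_0$ and all the terms in \eqref{est.main3} are
divided by $\nu^2$. The parameter $R^2$ becomes $\rho = \gamma R^2/\nu \ge 1$,
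and $T_\nu$ becomes $T_0 = \log\rho$. The left-hand side of
\eqref{est.main3} is then that of \eqref{est.prop}, with
$u_0 = v_0 - \alpha\varphi_\rho$. By \eqref{eq.Frullani},
\begin{align*}
  H(0) \,&=\, \frac12\|v_0\|^2 + \alpha\langle v_0,\Theta_\rho\rangle
  + \frac{\alpha^2}{2}\Av\bigl(|\Theta_\rho|^2-|U^G|^2\bigr) \\
  \,&\le\, \frac12\|v_0\|^2 + \frac{|\alpha|}{8\pi\rho}\|rv_{0,\theta}\|_1
  - \frac N2\log\rho~.
\end{align*}
The last term cancels exactly the term $NT_0/2$ in \eqref{est.prop}.
Moreover, $1-h(0) = e^{-\sigma/\rho} - rv_{0,\theta}/\kappa$, hence
\[
  Ne^{-T_0}\cC(0) \,\le\, \frac N\rho\iint|1-h(0)| \,\le\,
  N + \frac{|\alpha|}{8\pi\rho}\|rv_{0,\theta}\|_1~.
\]
The right-hand side of \eqref{est.prop} is therefore at most
\[
  \frac12\|v_0\|^2 + \frac{|\alpha|}{4\pi\rho}\|rv_{0,\theta}\|_1
  + N\Bigl(\frac12+\log2\Bigr)~.
\]
Since $\frac12+\log2 < \frac{4\pi}{10}$, this is bounded by $E_0$. \QED

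\subsection{Proof of Theorem~\ref{thm.main4}}

In this case $H$ need not be defined, and we use Lemma~\ref{lem.energy}
directly. Fix $T \ge 1$ and choose $s(T) = KT$, where
$K = 1 + 8C_0|\alpha|$. If $X = \sup_{[0,T]}\|u\|^2$, the last term in
\eqref{est.energy} is at most $X/(8T)$. Since $s(t) \le (1+KT)e^T$, we also
have $\|\varphi_{s(t)}\|^2 \le CT$ on $[0,T]$ by \eqref{eq.Frullani}. Here
and below, $C$ depends only on $\alpha$ and $\|u_0\|$. It follows that
\[
  H_s(0) \,\le\, C\sqrt T~, \qquad H_s(t) \,\ge\, \frac14\|u(t)\|^2 - CT~.
\]
Inserting these bounds into \eqref{est.energy}, we find
$X/4 \le CT + X/8$, hence $X \le CT$. At the final time we have the better
lower bound
\[
  H_s(T) \,\ge\, -\frac{\alpha^2}{2}\|\varphi_{KT}\|^2 \,\ge\,
  -\frac{\alpha^2}{8\pi}\log(KT) \,\ge\, -C\sqrt T~.
\]
Estimate \eqref{est.main4} now follows from \eqref{est.energy} with
$t = T$. \QED


\section{Convergence at almost every height}\label{sec.conv}

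In this section we prove Theorem~\ref{thm.main2}. We return to the variables
$(x,t)$, and the constants may depend on $\alpha$. The field \eqref{def.uy}
and the translated pressure again satisfy \eqref{eq.u}, \eqref{eq.p} and
\eqref{eq.LEI}. We define
\[
  J(y,t) \,=\, \int_{\R^3}\frac{|\nabla u^y|^2+|u^y_3|^2}{1+x_3^2}\dd x~.
\]
The mean of $J(y,t)$ over $y \in [0,\ell]$ is
$\pi(\|\nabla u(t)\|^2+\|u_3(t)\|^2)$. By Theorem~\ref{thm.main1} and
Fubini's theorem,
\begin{equation}\label{eq.good}
  \int_0^\infty J(y,t)\dd t \,<\, \infty~, \qquad
  \hbox{for almost every } y \in \R~.
\end{equation}
We fix such a $y$ and drop it from the notations. We shall first prove that
\begin{equation}\label{def.Y}
  Y(t) \,:=\, \int_{\R^3}\frac{|u(x,t)|^2}{(1+|x|^2)^2}\dd x
  ~\xrightarrow[t\to\infty]{}~ 0~.
\end{equation}
Note that $Y$ is locally bounded, since $u$ is periodic and $\|u\|$ is
locally bounded.

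\subsection{Local bounds on the velocity and the pressure}

For an axisymmetric field, $u_r/r$ and $u_\theta/r$ are entries of the
matrix $\nabla u$ in the cylindrical frame. Hence
\begin{equation}\label{est.axi}
  |u|^2 \,\le\, (1+r^2)\bigl(|\nabla u|^2+u_3^2\bigr)~, \qquad
  |F| \,\le\, |u|^2 + C\bigl(|\nabla u|+|u_3|\bigr)~.
\end{equation}
In particular $Y \le J$. Let $B_R$ be the ball of radius $R \ge 1$ centered
at the origin. From the definitions,
\begin{equation}\label{est.ball}
  \|u\|_{L^2(B_R)} \,\le\, CR^2Y^{1/2}~, \qquad
  \|\nabla u\|_{L^2(B_R)} + \|u_3\|_{L^2(B_R)} \,\le\, CRJ^{1/2}~.
\end{equation}
Sobolev's inequality gives $\|u\|_{L^6(B_R)} \le CRJ^{1/2}$. By
interpolation,
\begin{equation}\label{est.L4}
  \|u\|_{L^4(B_R)}^2 \,\le\, CR^{5/2}J~, \qquad
  \|u\|_{L^3(B_R)}^3 \,\le\, CR^{9/2}JY^{1/2}~.
\end{equation}

\begin{lem}\label{lem.pressure}
For each $R \ge 1$ there is a function $c_R(t)$ such that
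\begin{align}\label{est.p1}
  \|p-c_R\|_{L^2(B_R)} \,&\le\, CR^{5/2}\bigl(J+J^{1/2}\bigr)~,\\
  \label{est.p2}
  \|p-c_R\|_{L^{3/2}(B_R)} \,&\le\, C_R\bigl(\|u\|_{L^3(B_{2R})}^2 + Y
  + J^{1/2}\bigr)~.
\end{align}
\end{lem}

\noindent{\bf Proof.} According to \eqref{eq.p}, we have
$p - c_R = p_1+p_2+p_3$ in $B_R$, where
\[
  p_1 \,=\, (-\Delta)^{-1}\partial_i\partial_j(1_{B_{2R}}F_{ij})~, \qquad
  p_2 \,=\, 3(-\Delta)^{-1}\partial_3(1_{B_{2R}}u_3)~,
\]
and $p_3$ is the contribution of the exterior of $B_{2R}$, normalized by
$p_3(0) = 0$. The Calder\'on-Zygmund theorem gives
$\|p_1\|_{L^m} \le C\|F\|_{L^m(B_{2R})}$ for $m = 2$ and $m = 3/2$. Young's
inequality gives
$\|p_2\|_{L^2(B_R)} \le CR\|u_3\|_{L^2(B_{2R})} \le CR^2J^{1/2}$. Finally, by
\eqref{est.axi} and the Cauchy-Schwarz inequality,
\[
  \sup_{B_R}|\nabla p_3| \,\le\, C\int_{|x|\ge2R}\Bigl(\frac{|F|}{|x|^4}
  + \frac{|u_3|}{|x|^3}\Bigr)\dd x \,\le\, C\bigl(Y+J^{1/2}\bigr)~,
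\]
because $(1+x_3^2)|x|^{-6}$ is integrable outside $B_1$. Both estimates now
follow from \eqref{est.axi}--\eqref{est.L4} and $Y \le J$. \QED

\subsection{Decay of the weighted energy}

We decompose $(1+|x|^2)^{-2} = \sum_R\psi_R$, where $R$ runs over
$2,4,8,\dots$. Here $\psi_R \ge 0$ is smooth, is supported in $B_R$,
vanishes in $B_{R/4}$ if $R \ge 4$, and satisfies
$|\nabla^j\psi_R| \le CR^{-4-j}$ for $j \le 2$. We test \eqref{eq.LEI} with
$\psi_R$. Since $u$ is divergence-free, we may replace $p$ by $p-c_R$.

As $|V^B| \le C(1+|x|)$ and $|\nabla V^B| \le C$, the sum over $R$ of all
terms that are quadratic in $u$, other than the dissipation, is bounded by
$CY \le CJ^{1/2}Y^{1/2}$. By \eqref{est.ball}, \eqref{est.L4} and
\eqref{est.p1}, the remaining terms satisfy
\[
  \int_{\R^3}\bigl(|u|^3+2|p-c_R||u|\bigr)|\nabla\psi_R|\dd x \,\le\,
  CR^{-1/2}\bigl(J+J^{1/2}\bigr)Y^{1/2}~,
\]
which is summable over $R$. Hence, for almost all $t_1 < t_2$,
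\begin{equation}\label{est.Y}
  Y(t_2) \,\le\, Y(t_1) + C\int_{t_1}^{t_2}\bigl(J+J^{1/2}\bigr)Y^{1/2}\dd t~.
\end{equation}
Let $\epsilon_n = \int_n^{n+2}J\dd t$, which tends to zero by
\eqref{eq.good}. Since $Y \le J$, we can choose an admissible time
$t_1 \in (n,n+1)$ with $Y(t_1) \le \epsilon_n$. If $m_n$ is the essential
supremum of $Y$ over $(t_1,n+2)$, then \eqref{est.Y} gives
\[
  m_n \,\le\, \epsilon_n + C\bigl(\epsilon_n+\epsilon_n^{1/2}\bigr)m_n^{1/2}~.
\]
Thus $m_n \to 0$. As $Y$ is lower semicontinuous, by weak continuity of
$u$, this proves \eqref{def.Y}.

\subsection{Eventual regularity}

We use the following form of the criterion of Caffarelli, Kohn and
Nirenberg, see \cite[Lemma~2.2]{ESS}. For $\varrho > 0$, let $Q_\varrho$ be
the cylinder $\{|x-x_0| < \varrho,\ t_0-\varrho^2 < t < t_0\}$. There are
absolute constants $\varepsilon_0 > 0$ and $C_k$ with the following
property. If $(V,P)$ is a suitable weak solution of \eqref{eq.NS} in
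$Q_\varrho$, with $\nu = 1$, and if
\begin{equation}\label{eq.CKN}
  \frac{1}{\varrho^2}\int_{Q_\varrho}\bigl(|V|^3+|P|^{3/2}\bigr)\dd x\dd t
  \,<\, \varepsilon_0~,
\end{equation}
then for all $k \in \N$ the derivative $\nabla^kV$ is continuous in
$\overline{Q}_{\varrho/2}$ and bounded there by $C_k\varrho^{-k-1}$.

Fix $R \ge 1$. By \eqref{eq.good}, \eqref{def.Y}, \eqref{est.L4} and
\eqref{est.p2},
\begin{equation}\label{eq.small}
  \lim_{t_0\to\infty}\int_{t_0-1}^{t_0}\int_{B_{2R}}
  \bigl(|u|^3+|p-c_{2R}|^{3/2}\bigr)\dd x\dd t \,=\, 0~.
\end{equation}
We apply the criterion to $V = V^B+u$ and $P = P^B+p-c_{2R}$, at all points
$x_0 \in B_R$. Since $V^B$ and $P^B$ are bounded in $B_{2R}$, their
contribution to the left-hand side of \eqref{eq.CKN} is at most
$C_R\varrho^3$. We fix $\varrho \in (0,1)$ so that this is less than
$\varepsilon_0/2$. By \eqref{eq.small}, condition \eqref{eq.CKN} then holds
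for all $x_0 \in B_R$ and all $t_0$ larger than some $t_R$. Consequently,
every spatial derivative of $u$ is bounded in $B_R\times(t_R,\infty)$. Since
$u(t) \to 0$ in $L^2(B_R)$ by \eqref{def.Y}, interpolation shows that
$u(t) \to 0$ in $C^k(B_R)$ for every $k$. The proof of
Theorem~\ref{thm.main2} is complete. \QED


\section{Appendix: Proof of Lemma~\ref{lem.Casimir}}\label{sec.app}

We may assume that $\cR(T) < \infty$. We first consider a convex function
$\Phi \in C^2(\R)$ such that
\begin{equation}\label{eq.Phi}
  \Phi \,\ge\, 0~, \qquad \Phi(1) \,=\, 0~, \qquad |\Phi_c| \,\le\, 1~,
  \qquad b \,:=\, \Phi_{cc} \hbox{ is bounded}~.
\end{equation}
On compact subsets of $\{\sigma > 0\}$, the function $h$ and its spatial
gradient are square integrable in space-time. By \eqref{eq.h},
$\partial_th$ is the sum of the divergence of an $L^2$ field and of an $L^1$
function. We mollify \eqref{eq.h} in $(\sigma,y,t)$, multiply by
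$\Phi_c(h_n)$, where $h_n$ is the mollified function, and pass to the limit.
This is legitimate because $\nabla h_n$ converges in $L^2_{loc}$, while
$\Phi_c(h_n)$ and $b(h_n)$ are bounded and converge almost everywhere along
a subsequence. We find that $\phi = \Phi(h)$ satisfies
\begin{equation}\label{eq.renorm}
  \partial_t\phi + \nabla\cdot(\bar u\phi) - \sigma(\phi''+\phi')
  - \partial_3^2\phi + \sigma b(h)(h')^2 \,\le\, |f|
\end{equation}
in the sense of distributions on $\{\sigma > 0,\ t > 0\}$. The nonnegative
term $b(h)(\partial_3h)^2$ has been dropped from the left-hand side.

Let $\chi$ be a smooth nonincreasing function, equal to $1$ on $[0,1]$ and
to $0$ on $[2,\infty)$. For small $\epsilon$ and large $R$, we set
\[
  \chi_\epsilon \,=\, \chi(\sigma/\epsilon)~, \qquad
  \chi^R \,=\, \chi(\sigma e^t/R)~, \qquad
  \zeta \,=\, \chi^R-\chi_\epsilon~, \qquad
  \beta(t) \,=\, \min\bigl(1,e^{t-T_0}\bigr)~.
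\]
The outer cut-off is transported by the strain, so that
$\partial_t\zeta - (\sigma\zeta)' = -\zeta + \sigma\chi_\epsilon'$. We test
\eqref{eq.renorm} with $\beta\zeta$. Using the strong continuity of $u$ at
$t = 0$, we obtain for almost every $T \ge T_0$
\begin{align}\nonumber
  \iint\phi\zeta\,\Big|_{t=T} &+ \int_0^T\!\!\iint\Bigl((\beta-\dot\beta)\phi
  + \beta\sigma b(h)(h')^2\Bigr)\zeta\dd t \\ \label{est.trunc}
  \,&\le\, e^{-T_0}\iint\Phi(h(0)) + \int_0^T\beta\Bigl(S_\epsilon + S^R
  + \iint|f|\Bigr)\dd t~,
\end{align}
where
\[
  S_\epsilon \,=\, \iint\phi\Bigl(\sigma\chi_\epsilon'
  - (\sigma\chi_\epsilon)'' - \bar u\cdot\nabla\chi_\epsilon\Bigr)~, \qquad
  S^R \,=\, \iint\phi\Bigl((\sigma\chi^R)'' + \bar u\cdot\nabla\chi^R\Bigr)~.
\]

Near the axis we use the identity
$-\int_0^\infty(\sigma\chi_\epsilon)''\dd\sigma = 1$, the bound
$|(\sigma\chi_\epsilon)''| \le C/\epsilon$, and the estimates
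\[
  |\phi-\Phi(0)| \,\le\, |h| \,\le\, \sigma^{1/2}\|h'\|_{L^2(0,\infty)}~,
  \qquad |\bar u\cdot\nabla\chi_\epsilon| \,\le\, C\,\frac{|\bar u_r|}{r}
  \,\le\, C|\nabla\bar u|~.
\]
Since $\phi \le C(1+|\bar u|)$ for $\sigma \le 1$, we get
\[
  |S_\epsilon-\Phi(0)| \,\le\, C\epsilon^{1/2}\Bigl(\iint(h')^2\Bigr)^{1/2}
  + C\iint_{\sigma\le2\epsilon}(1+|\bar u|)(1+|\nabla\bar u|)~.
\]
By dominated convergence, $S_\epsilon \to \Phi(0)$ in $L^1(0,T)$ as
$\epsilon \to 0$.

The integrand of $S^R$ is supported in the annulus
$A_R = \{R \le \sigma e^t \le 2R\}$. There we have
$|(\sigma\chi^R)''| \le C/r^2$, $|\nabla\chi^R| \le C/r$, and
$\phi \le |1-h| \le e^{-\sigma} + r|\bar u|/|\kappa|$. Since
$\iint_{A_R}r^{-2} \le C$, we obtain
\[
  |S^R| \,\le\, C\iint_{A_R}\bigl(e^{-\sigma}+|\bar u|^2\bigr)
  + C\Bigl(\iint_{A_R}|\bar u|^2\Bigr)^{1/2}~.
\]
Hence $S^R \to 0$ in $L^1(0,T)$ as $R \to \infty$.

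Finally, $\beta-\dot\beta$ vanishes for $t < T_0$ and equals $1$ for
$t > T_0$, and $\int_0^T\beta\dd t = T-T_0+1-e^{-T_0}$. All the terms in the
left-hand side of \eqref{est.trunc} are nonnegative. Fatou's lemma and
\eqref{def.R} thus yield \eqref{est.Casimir} for every $\Phi$ that satisfies
\eqref{eq.Phi}.

The two cases in the statement follow by monotone convergence. For $|1-c|$
we use the approximations $(n^{-2}+(1-c)^2)^{1/2} - n^{-1}$. For $\Psi$ we
use $\int_c^\infty(\tau-c)a_n(\tau)\dd\tau$, where the functions
$a_n \ge 0$ are continuous, compactly supported in $(0,1)$, and increase to
$a$. \QED


\end{document}
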